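\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{conj}[thm]{CONJECTURE}
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prob}[thm]{PROBLEM}
\newtheorem{prop}[thm]{PROPOSITION}

\newcommand{\mF}{{\mathbb F}}
\newcommand{\St}{{\rm St}}
\newcommand{\rist}{{\rm rist}}
\newcommand{\wt}{{\rm wt}}

\begin{document}

\title{Free subgroups and stabilizers of pro-$p$ actions on rooted trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider pro-$p$ groups of automorphisms of rooted trees, and the stabilizers of boundary points in such groups. We show that every weakly branch pro-$p$ group contains a non-abelian free pro-$p$ subgroup, which proves a conjecture of Wilson. We also prove the conjecture of Ab\'ert and Vir\'ag that a group of $p$-adic automorphisms which satisfies a law has Hausdorff dimension zero. Their stronger conjecture, that a closed group of positive dimension contains a non-abelian free pro-$p$ subgroup, is proved for self-similar groups, and for level-transitive groups whose dimension exceeds $1/p$ or is given by a limit. In these cases random elements of a point stabilizer generate a free pro-$p$ group. The results on random elements use a version for words of the local non-degeneracy condition of Gr\"oger and Lukina.
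\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Fix a prime $p$. Let $T$ be a spherically homogeneous rooted tree, and let $G$ be a closed pro-$p$ subgroup of $Aut(T)$. Then $G$ acts equicontinuously on the boundary $\partial T$, which is a Cantor set. We write $V_k$ for the $k$-th level of $T$, and $\St_G(k)$ for the subgroup which fixes $V_k$ pointwise. The paths through a vertex $v$ form a clopen set $\partial T_v$, and the \emph{rigid stabilizer} $\rist_G(v)$ consists of the elements of $G$ which fix every point outside of $\partial T_v$.

The group $G$ is \emph{level-transitive} if it is transitive on each $V_k$. A level-transitive group is \emph{weakly branch} if all rigid stabilizers are non-trivial, and it is \emph{branch} if $\prod_{v \in V_k}\rist_G(v)$ has finite index in $G$ for every $k$. This paper is concerned with the following problem.

\begin{prob}\label{prob-main}
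Find conditions on the action of $G$ on $\partial T$ which imply that $G$ contains a non-abelian free pro-$p$ subgroup.
\end{prob}

Abstract free subgroups are easier to find. Ab\'ert \cite{Abert} proved that random elements of a closed weakly branch group generate an abstract free group, see also \cite{FR}. For that purpose one may exclude the countably many possible relations one at a time. A free pro-$p$ group is uncountable, so in Problem \ref{prob-main} uncountably many relations must be excluded at once. In 2000 Wilson \cite{Wilson} made the following conjecture, which we quote in the form given in \cite[Section 1]{AV}.

\begin{conj}\label{conj-wilson}
Every just infinite branch pro-$p$ group contains a non-abelian free pro-$p$ subgroup.
\end{conj}

By the work of Grigorchuk, Herfort and Zalesskii \cite{GHZ}, the conjecture holds for groups which are not virtually torsion-free.

A second condition comes from Hausdorff dimension. Let $W$ be the group of \emph{$p$-adic automorphisms} of the $p$-ary tree, that is, the infinitely iterated wreath product of cyclic groups of order $p$. Let $\pi_k: W \to W_k$ be its action on $V_k$. For a subgroup $G \subset W$ set
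$$\gamma_k(G) = \frac{\log |\pi_k(G)|}{\log |W_k|}, \qquad \dim G = \liminf_{k \to \infty} \gamma_k(G).$$
Then $\dim G$ is the Hausdorff dimension of the closure of $G$ \cite{BS}. Ab\'ert and Vir\'ag \cite{AV} made the two conjectures below. The first one is recalled in \cite[Section 1]{FA1}. The second one is \cite[Conjecture 8]{AV}, and it implies the first.

\begin{conj}\label{conj-av}
Let $G \subset W$ be a closed subgroup with $\dim G > 0$. Then
\begin{enumerate}
\item $G$ satisfies no non-trivial group law;
\item $G$ contains a non-abelian free pro-$p$ subgroup.
\end{enumerate}
\end{conj}

They showed that solvable groups have dimension zero, and they treated (2) for level-transitive groups of dimension $1$ \cite[Theorems 6 and 9]{AV}. Fari\~na-Asategui \cite{FA1} treated (1) for self-similar groups.

In this paper we prove Conjecture \ref{conj-wilson} and Conjecture \ref{conj-av}(1), and we prove Conjecture \ref{conj-av}(2) under an additional hypothesis.

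\medskip
Our free subgroups lie in the stabilizer $G_x$ of a point $x \in \partial T$. Following \cite{GL}, denote by $[G]_x$ the group of elements which are the identity on some neighborhood of $x$. The remaining elements of $G_x$ are said to have \emph{non-trivial holonomy} at $x$.

\begin{thm}\label{thm-branch}
Let $T$ be a spherically homogeneous tree, and let $G \subset Aut(T)$ be a closed weakly branch pro-$p$ group. For every $x \in \partial T$ and every $r \geq 1$, the stabilizer $G_x$ contains a free pro-$p$ group of rank $r$ whose intersection with $[G]_x$ is trivial. In particular, Conjecture \ref{conj-wilson} is true.
\end{thm}

In the next theorem nothing is assumed about rigid stabilizers, and the free subgroups are typical for the Haar measure.

\begin{thm}\label{thm-random}
Let $G \subset W$ be a closed level-transitive group with $\dim G > 0$. Suppose that $\St_G(k) \ne \St_G(k+1)$ for all but finitely many $k$. Then for every $x \in \partial T$ and every $r \geq 1$, almost every $r$-tuple of elements of $G_x$ freely generates a free pro-$p$ group whose intersection with $[G]_x$ is trivial.
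\end{thm}

\begin{cor}\label{cor-av}
A closed subgroup $G \subset W$ with $\dim G>0$ contains a non-abelian free pro-$p$ subgroup in each of the following cases:
\begin{enumerate}
\item $G$ is self-similar.
\item $G$ is level-transitive and $\dim G > 1/p$.
\item $G$ is level-transitive and the sequence $\gamma_k(G)$ converges.
\end{enumerate}
\end{cor}

Our density argument for random elements is taken from Gr\"oger and Lukina \cite{GL}, who build on Hurder and Katok \cite{HK}. In \cite{GL} a tree automorphism is called \emph{locally non-degenerate} if it moves a definite proportion of the points in every ball on which it is not the identity, with a constant independent of the ball. The Lebesgue density theorem then shows that its fixed points with non-trivial holonomy form a null set. We transfer this argument from the boundary of the tree to the space of $r$-tuples in the group, where solutions of an equation take the place of fixed points.

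For a closed subgroup $H \subset W$, let $\mu$ be the Haar probability measure on the direct power $H^r$. A \emph{ball} in $H^r$ is a coset of $\St_H(\ell)^r$, for some $\ell \geq 0$.

\begin{defn}\label{defn-nondeg}
A Borel set $\Omega \subset H^r$ is \emph{locally non-degenerate} if there is $\alpha>0$ such that $\mu(\Omega \cap U) \geq \alpha \,\mu(U)$ for all sufficiently small balls $U$.
\end{defn}

Let $F$ be the free pro-$p$ group of rank $r$. Its elements are called \emph{pro-$p$ words}. Each non-trivial pro-$p$ word has a finite \emph{degree}, see Section \ref{subsec-words}.

\begin{thm}\label{thm-words}
Let $G \subset W$ be a closed subgroup which is weakly branch or satisfies $\sum_k \gamma_k(G) = \infty$. If $w \in F$ has degree $n$, then the set $\{a \in G^r \mid w(a) \ne 1\}$ is locally non-degenerate with $\alpha = 2^{-n}$, and it has full measure.
\end{thm}

The reason is that every ball is covered by configurations of $2^n$ tuples which cannot all be solutions of $w=1$. The size of a configuration does not depend on the ball, and finitely many configurations serve for all words of degree $n$. These two facts are what we need for Theorems \ref{thm-branch} and \ref{thm-random}. They also give Conjecture \ref{conj-av}(1) in a quantitative form, with no assumption of transitivity.

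\begin{thm}\label{thm-laws}
Let $G \subset W$ be a subgroup.
\begin{enumerate}
\item If $G$ satisfies a non-trivial law of length $n$, or a pro-$p$ identity of degree $n$, then $\sum_{k \geq 1} \gamma_k(G) \leq 4(n-1)$. In particular $\dim G = 0$.
\item If $G$ is closed and $\dim G > 0$, then almost every $r$-tuple in $G$ freely generates an abstract free group. If in addition $G$ is topologically generated by $r$ elements, then it has a dense free subgroup of rank $r$.
\end{enumerate}
\end{thm}

Dense free subgroups were obtained in \cite[Theorem 10]{AV} for groups of dimension $1$.

\medskip
We do not prove Conjecture \ref{conj-av}(2) in full. What remains are the intransitive groups, and the groups which are not weakly branch and satisfy $\St_G(k) = \St_G(k+1)$ infinitely often. In Section \ref{sec-example} we construct a closed group of dimension $1/p$ which acts freely and transitively on $\partial T$. Thus the additional hypothesis in Theorem \ref{thm-random} cannot be omitted.

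The example also bears on earlier work. According to \cite[Theorem 2.1]{FA2}, as quoted in \cite[Section 1]{FA3}, in a closed level-transitive group of positive dimension almost all vertex stabilizers induce weakly branch groups on their subtrees. This would reduce Conjecture \ref{conj-av} for such groups to the weakly branch case. Our example shows that the statement does not hold in this generality. We use no result which derives weak branching from dimension.

\medskip
Section \ref{sec-trees} sets up coordinates on the tree and recalls the Magnus expansion. In Section \ref{sec-chains} we introduce chains of tree automorphisms, and find long chains in the groups under consideration. Section \ref{sec-words} derives local non-degeneracy from chains, and proves Theorem \ref{thm-words}. Theorems \ref{thm-branch} and \ref{thm-random} are proved in Section \ref{sec-stabilizers}. Section \ref{sec-example} contains the example, and Section \ref{sec-applications} contains the proofs of Corollary \ref{cor-av} and Theorem \ref{thm-laws}.

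\section{Pro-$p$ actions on trees}\label{sec-trees}

Here we collect the background used in the proofs. The description of $W$ by polynomials goes back to Kaloujnine \cite{Kal}.

\subsection{Coordinates}\label{subsec-coordinates}

In the $p$-ary tree we identify $V_k$ with $\mF_p^k$, and $\partial T$ with the set of sequences $x = (x_0,x_1,\ldots)$ in $\mF_p$. We write $x|k = (x_0,\ldots,x_{k-1})$. Let $A_j$ be the algebra of all functions $V_j \to \mF_p$. The group $W$ consists of the maps
\begin{align}\label{eq-labels} (g \cdot x)_j = x_j + g_j(x|j), \qquad j \geq 0, \end{align}
where the \emph{labels} $g_j \in A_j$ are arbitrary. The same formula with $j<k$ describes $W_k$.

\begin{lemma}\label{lemma-step}
Let $Q$ be a pro-$p$ group with open subgroups $P' \subset P$ such that $|P:P'| = p$. Suppose $Q/P$ is identified with $V_k$ so that $Q$ acts through $W_k$, and the coset $P$ is the zero vertex. Then there is such an identification of $Q/P'$ with $V_{k+1}$, under which $Q/P' \to Q/P$ is the projection $V_{k+1} \to V_k$.
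\end{lemma}

\proof The subgroup $P'$ is normal in $P$. The group $P/P' \cong \mF_p$ acts on $Q/P'$ on the right. This action commutes with that of $Q$, and is simply transitive on each fiber over $Q/P$. Choose a base point in each fiber, taking $P'$ in the fiber over $P$. This identifies the fibers with $\mF_p$, and $Q$ maps fibers to fibers by translations.
\endproof

Let $G$ be a closed level-transitive pro-$p$ group of automorphisms of any spherically homogeneous tree. The stabilizers of the vertices along a path form a descending sequence of open subgroups, which we can refine so that consecutive indices equal $p$. By Lemma \ref{lemma-step}, the action on the boundary is then conjugate to the action of a closed level-transitive subgroup of $W$. Conjugacy preserves the groups $G_x$ and $[G]_x$. It also preserves weak branching, which says that every non-empty open set supports a non-trivial element. So from now on $T$ is the $p$-ary tree.

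\subsection{Layers}

Let $D$ be a subgroup of $W$, or of $W_k$ with $k>j$. The $j$-th \emph{layer} of $D$ and its \emph{rate} are
$$L_j(D) = \{g_j \mid g \in \St_D(j)\} \subset A_j, \qquad \rho_j(D) = p^{-j}\dim_{\mF_p} L_j(D).$$
The layer is a subspace, isomorphic to $\St_D(j)/\St_D(j+1)$. The level $j$ is \emph{active} for $D$ if $L_j(D) \ne 0$.

We make $A_j$ a right module by setting $\varphi \cdot b = \varphi \circ b$ for a tree automorphism $b$. If $g \in \St_D(j)$, then $(b^{-1}gb)_j = g_j \cdot b$. Hence $L_j(D)$ is invariant under every group which normalizes $D$. A finite $p$-group acting on a non-zero $\mF_p$-vector space fixes a non-zero vector, which gives the following.

\begin{lemma}\label{lemma-constants}
If a subgroup $Q$ of $W$ or of $W_k$ is transitive on $V_j$, then every non-zero $Q$-invariant subspace of $A_j$ contains the constant functions.
\end{lemma}

Rates are related to dimension by
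$$\gamma_k(G) = \frac{\sum_{j<k} p^j \rho_j(G)}{\sum_{j<k} p^j} \leq \sum_{j<k} 2^{j-k+1}\rho_j(G).$$
Summing these inequalities and using $\rho_j \leq 1$, we obtain
\begin{align}\label{eq-sums}
\sum_{k \geq 1}\gamma_k(G) \leq 2\sum_{j \geq 0}\rho_j(G), \qquad\quad
\sum_{i=\ell+1}^{\ell+k}\gamma_i(G) \leq 2 + 2\sum_{j=\ell}^{\ell+k-1}\rho_j(G).
\end{align}

\subsection{Weights}

Let $t_i$ be the $i$-th coordinate function. Then $A_k = \mF_p[t_0,\ldots,t_{k-1}]/(t_i^p - t_i)$, and we regard $A_j$ as a subalgebra of $A_k$ for $j \leq k$. The \emph{monomials} $\prod t_i^{e_i}$ with $0 \leq e_i \leq p-1$ form a basis. Put $B = 2p$, and give such a monomial the \emph{weight} $\sum e_i B^i$. Distinct monomials have distinct weights. The \emph{leading term} of a non-zero function $\varphi$ is its term of largest weight, and $\wt(\varphi)$ is this weight. We set $\wt(0) = -\infty$. The elements of a subspace $L$ have exactly $\dim_{\mF_p} L$ distinct leading monomials. Since $(p-1)/(B-1) < 1/2$, we have
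\begin{align}\label{eq-half} \wt(\varphi) < B^j/2 \quad \textrm{ for all } \varphi \in A_j. \end{align}

The weight satisfies $\wt(\varphi\psi) \leq \wt(\varphi) + \wt(\psi)$, and the associated graded algebra is
$${\rm gr}\,A_k = \mF_p[t_0,\ldots,t_{k-1}]/(t_i^p).$$
A linear operator on $A_k$ which lowers weights by at least $\delta$ induces an operator of degree $-\delta$ on ${\rm gr}\,A_k$, called its \emph{symbol}. When operators are composed, the numbers $\delta$ add and the symbols compose. We write $\partial_j = \partial/\partial t_j$.

\begin{lemma}\label{lemma-symbol}
Let $g \in W_k$, and let $g-1$ be the operator $\varphi \mapsto \varphi \cdot g - \varphi$ on $A_k$.
\begin{enumerate}
\item The operator $g-1$ strictly lowers the weight of every non-zero function.
\item Suppose $g$ fixes $V_j$ pointwise and $g_j$ has leading term $m$. Then $g-1$ lowers weights by at least $\delta = B^j - \wt(m) > 0$, and its symbol is $m\,\partial_j$.
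\end{enumerate}
\end{lemma}

\proof The image of $\prod t_i^{e_i}$ under $g$ is $\prod (t_i + g_i)^{e_i}$. In the expansion of this product, each replacement of a factor $t_i$ by $g_i$ lowers the weight by more than $B^i/2$, by \eqref{eq-half}. This proves (1).

In (2) we have $g_i = 0$ for $i<j$. A replacement with $i = j$ lowers the weight by at least $\delta$, and a replacement with $i>j$ lowers it by more than $B^{j+1}/2 > \delta$. So only the terms with exactly one replacement, made at $i=j$, contribute to the symbol. Their contribution is $m\,\partial_j \prod t_i^{e_i}$.
\endproof

\subsection{Pro-$p$ words}\label{subsec-words}

Let $F$ be the free pro-$p$ group on $y_1,\ldots,y_r$. For a pro-$p$ group $Q$ and $a \in Q^r$, let $w \mapsto w(a)$ be the continuous homomorphism $F \to Q$ which maps $y_i$ to $a_i$. The evaluation map $F \times Q^r \to Q$ is continuous.

The \emph{Magnus expansion} $y_i \mapsto 1+X_i$ embeds $F$ continuously in the group of units of the algebra $\mF_p\langle\langle X_1,\ldots,X_r\rangle\rangle$ of power series in non-commuting variables, see \cite[Chapter 7]{Koch}. The \emph{degree} of $w \ne 1$ is the least degree of a monomial which occurs in $w-1$. The non-trivial words of degree at most $n$ form a compact subset of $F$.

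If $Q$ is a finite $p$-group, then the augmentation ideal of $\mF_p[Q]$ is nilpotent. So we may substitute $X_i = a_i - 1$ in the expansion of $w$, and the result is $w(a)$.

\section{Chains of tree automorphisms}\label{sec-chains}

A chain is a sequence of automorphisms in which the leading term of each label involves the coordinate moved by the next automorphism.

\begin{defn}\label{defn-chain}
Elements $h_1,\ldots,h_n \in W_k$ form a \emph{chain of length $n$} if there are levels $k > j_1 > \cdots > j_n \geq 0$ such that $h_s$ fixes $V_{j_s}$ pointwise, and the following holds.
\begin{enumerate}
\item For $s<n$, the label of $h_s$ at level $j_s$ has leading term $t_{j_{s+1}}m_s$, where $m_s$ is a monomial in the variables $t_i$ with $j_{s+1} < i < j_s$.
\item The label of $h_n$ at level $j_n$ is the constant $1$.
\end{enumerate}
Let $D$ be a closed subgroup of a pro-$p$ group $Q$. The pair $(Q,D)$ \emph{carries a chain of length $n$} if there is a continuous homomorphism $\theta: Q \to W_k$, for some $k$, such that $\theta(D)$ contains a chain of length $n$.
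\end{defn}

The last $d$ elements of a chain form a chain of length $d$.

\subsection{Chains from leading monomials}

Let $Q \subset W_k$ be transitive on $V_k$, and let $D$ be a normal subgroup of $Q$. For levels $i<j<k$ which are active for $D$, write $i \to j$ if $t_i$ divides the leading monomial of some element of $L_j(D)$.

\begin{lemma}\label{lemma-path}
If $j_n \to \cdots \to j_1$ are active levels, then $D$ contains a chain of length $n$.
\end{lemma}

\proof By Lemma \ref{lemma-constants}, the layer of $D$ at each active level contains the constant $1$. This provides $h_n$. It remains to show that if $i \to j$, then $L = L_j(D)$ has an element with leading term $t_i m$, where $m$ is a monomial in $t_{i+1},\ldots,t_{j-1}$.

Take $\varphi \in L$ whose leading monomial is divisible by $t_i$, and take $g \in \St_D(i)$ with $g_i = 1$. The operator $g-1$ preserves $L$, and has symbol $\partial_i$. Applying it repeatedly, we reduce the exponent of $t_i$ in the leading monomial to $1$. The leading coefficient stays non-zero, since exponents are less than $p$. So we may assume that the leading monomial of $\varphi$ is $u\, t_i m$, where $u$ is a monomial in $A_i$ and $m$ is as above.

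To remove $u$, let $M^-$ be the space of functions in $A_j$ of weight less than $\wt(t_i m)$, and let $M = t_i m A_i \oplus M^-$. Then $\varphi \in M - M^-$. By \eqref{eq-half}, a monomial lies in $M^-$ if and only if its part in the variables $t_i,\ldots,t_{j-1}$ does. Hence $A_i M^- \subset M^-$. By Lemma \ref{lemma-symbol}(1), the space $M^-$ is $Q$-invariant, and $(t_i m) \cdot b \in t_i m + M^-$ for all $b \in Q$. Therefore
$$(t_i m\, \psi)\cdot b \in t_i m\,(\psi \cdot b) + M^- \quad \textrm{ for all } \psi \in A_i, \ b \in Q.$$
Thus $M$ is $Q$-invariant, and the map $M \to A_i$ which takes the coefficient of $t_i m$ is $Q$-equivariant. The image of $L \cap M$ is a non-zero invariant subspace of $A_i$, so it contains $1$ by Lemma \ref{lemma-constants}. A preimage of $1$ in $L \cap M$ has leading term $t_i m$.
\endproof

\subsection{Chains in weakly branch groups}

\begin{prop}\label{prop-chainbranch}
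Let $Q \subset W$ be closed and level-transitive, and let $D$ be a closed normal subgroup of $Q$. Suppose $\rist_D(u) \ne \{1\}$ for every vertex $u$. Then $(Q,D)$ carries chains of every length.
\end{prop}

\proof Since $D$ is non-trivial, it has an active level. Given an active level $i$, choose $u \in V_{i+1}$ and a non-trivial $g \in \rist_D(u)$. Let $j$ be the least level with $g_j \ne 0$. Then $j$ is active, $j>i$, and $g_j$ vanishes at the vertices which do not descend from $u$. So
$$g_j = \psi(t_{i+1},\ldots,t_{j-1}) \prod_{s \leq i}\left(1 - (t_s - u_s)^{p-1}\right)$$
for some $\psi \ne 0$, and the leading monomial of $g_j$ is divisible by $t_i$. Thus $i \to j$. We iterate this step, and apply Lemma \ref{lemma-path} to $\pi_k(Q)$ and $\pi_k(D)$ with $k$ large.
\endproof

\subsection{Chains in groups with large layers}

In the next statement $Q$ need not be transitive.

\begin{prop}\label{prop-chainrates}
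Let $Q \subset W_k$ be a subgroup, and let $D$ be normal in $Q$. If $\sum_{j<k}\rho_j(D) > 2(n-1)$, then $(Q,D)$ carries a chain of length $n$.
\end{prop}

\proof First let $Q$ be transitive on $V_k$. We use the coloring argument of Mirsky \cite{Mirsky}. Color each active level $j$ by the largest number of levels in a sequence $i \to \cdots \to j$ ending at $j$. If the color $n$ occurs, then we are done by Lemma \ref{lemma-path}. Otherwise there are at most $n-1$ colors.

Two levels of the same color are never joined by an arrow. Hence, if $j$ is preceded by $e$ levels of its own color, then the $e$ corresponding variables occur in no leading monomial of $L_j(D)$. There are then at most $p^{j-e}$ leading monomials, so $\rho_j(D) \leq p^{-e}$. The rates in one color add up to at most $\sum_{e \geq 0} p^{-e} \leq 2$. So $\sum_{j<k} \rho_j(D) \leq 2(n-1)$, contrary to the hypothesis.

In general, for a $Q$-orbit $O \subset V_k$ let $O_j$ be its projection to $V_j$, which is again an orbit. Let $\rho_j(O)$ be the dimension of the restriction of $L_j(D)$ to $O_j$, divided by $|O_j|$. The dimension of $L_j(D)$ is at most the sum of the dimensions of its restrictions to the orbits in $V_j$. It follows that
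$$\rho_j(D) \leq \sum_{O} \frac{|O|}{p^k}\,\rho_j(O).$$
The coefficients $|O|/p^k$ add up to $1$, so some orbit $O$ satisfies $\sum_{j<k}\rho_j(O) > 2(n-1)$.

For each $j<k$, either every vertex of $O_j$ has $p$ children in $O_{j+1}$, or every vertex has exactly one. In the second case $\rho_j(O) = 0$, and on $O$ the coordinate $x_j$ is a function of the preceding coordinates. Deleting all coordinates of the second kind identifies $O$ with some $V_{k'}$, and the action of $Q$ on $O$ keeps the form \eqref{eq-labels}. We obtain a homomorphism $\theta: Q \to W_{k'}$ with transitive image. If a retained level $j$ becomes the level $i$, then $|O_j| = p^i$, and $L_i(\theta(D))$ contains the restriction of $L_j(D)$ to $O_j$. Hence $\sum_{i<k'}\rho_i(\theta(D)) > 2(n-1)$, and the transitive case applies.
\endproof

\section{Locally non-degenerate words}\label{sec-words}

We now use a chain to detect the lowest terms of the Magnus expansion. The alternating sum below is the usual device for linearizing an identity. For identities on cosets in pro-$p$ groups, compare Wilson and Zelmanov \cite{WZ}.

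\subsection{Configurations which contain a non-solution}

Let $h_1,\ldots,h_n \in W_k$ be a chain, and let $\iota: \{1,\ldots,n\} \to \{1,\ldots,r\}$ be a map. For $S \subset \{1,\ldots,n\}$ define a tuple $h^{\iota,S} \in W_k^r$ by
$$h^{\iota,S}_i = \prod_{s \in S, \ \iota(s) = i} h_s,$$
where the factors are taken in increasing order of $s$. Tuples are multiplied entrywise.

\begin{prop}\label{prop-cube}
Let $w \in F$ have degree $n$, and suppose the coefficient $c$ of $X_{\iota(1)}\cdots X_{\iota(n)}$ in its Magnus expansion is non-zero. Then for every $b \in W_k^r$ there is a set $S$ such that $w(b\,h^{\iota,S}) \ne 1$.
\end{prop}

\proof Consider the element
$$\Delta = \sum_{S \subset \{1,\ldots,n\}} (-1)^{n-|S|}\, w(b\,h^{\iota,S}) \in \mF_p[W_k].$$
If all values $w(b\,h^{\iota,S})$ are trivial, then $\Delta = 0$. So it is enough to show that $t_{j_1} \cdot \Delta \ne 0$ in $A_k$.

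Let $P$ be the power series in non-commuting variables $Z_1,\ldots,Z_r,Y_1,\ldots,Y_n$ obtained from the expansion of $w$ by the substitution
$$X_i = (1+Z_i)\prod_{\iota(s) = i}(1+Y_s) - 1.$$
The linear part of the right-hand side is $Z_i + \sum_{\iota(s)=i}Y_s$. Since $w-1$ starts in degree $n$, the coefficient of $Y_1Y_2\cdots Y_n$ in $P$ equals $c$.

We obtain $w(b\,h^{\iota,S})$ from $P$ by setting $Z_i = b_i-1$, $Y_s = h_s-1$ for $s \in S$, and $Y_s = 0$ for $s \notin S$. In the alternating sum, every monomial which omits some $Y_s$ cancels. So $\Delta$ is the sum of those terms of $P$ which contain all of $Y_1,\ldots,Y_n$, evaluated at $Z_i = b_i-1$ and $Y_s = h_s-1$.

By Lemma \ref{lemma-symbol}, each $Z_i$ strictly lowers weights. For $s<n$ the operator $Y_s$ lowers weights by at least $\delta_s = B^{j_s} - B^{j_{s+1}} - \wt(m_s)>0$, and has symbol $\sigma_s = t_{j_{s+1}}m_s\,\partial_{j_s}$. The operator $Y_n$ lowers weights by at least $\delta_n = B^{j_n}$, and has symbol $\sigma_n = \partial_{j_n}$. The monomials $m_s$ involve disjoint sets of variables, so $m = m_1\cdots m_{n-1}$ is a monomial, and
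$$\wt(t_{j_1}) - (\delta_1+\cdots+\delta_n) = \wt(m).$$
Hence a term of $\Delta$ which contains some $Z_i$, or contains some $Y_s$ twice, maps $t_{j_1}$ to a function of weight less than $\wt(m)$.

The remaining terms are multiples of the products $Y_{s_1}\cdots Y_{s_n}$, where $(s_1,\ldots,s_n)$ is a permutation of $(1,\ldots,n)$. The action is on the right, so the component of weight $\wt(m)$ in $t_{j_1}\cdot Y_{s_1}\cdots Y_{s_n}$ is found by applying $\sigma_{s_1}$ first, then $\sigma_{s_2}$, and so on. None of the variables $t_{j_1},\ldots,t_{j_n}$ occurs in $m$. Therefore $t_{j_s}m_1\cdots m_{s-1}$ is annihilated by every symbol except $\sigma_s$. The symbol $\sigma_s$ maps it to $t_{j_{s+1}}m_1\cdots m_s$ if $s<n$, and to $m$ if $s=n$. So only the identity permutation contributes, and $t_{j_1}\cdot\Delta$ has leading term $c\,m \ne 0$.
\endproof

Set $N(n) = \sum_{d=1}^n (2r)^d$.

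\begin{cor}\label{cor-cube}
Suppose $(Q,D)$ carries a chain of length $n$. Then there is a set $C \subset D^r$ with $|C| \leq N(n)$ which has the following property. For every word $w$ of degree $d \leq n$ there is $C_w \subset C$ with $|C_w| \leq 2^d$, such that for every $b \in Q^r$ we have $w(bh) \ne 1$ for some $h \in C_w$.
\end{cor}

\proof Let $\theta$ be as in Definition \ref{defn-chain}. For each $d \leq n$ take a chain of length $d$ in $\theta(D)$. It defines tuples $h^{\iota,S}$, indexed by $(2r)^d$ pairs $(\iota,S)$. Choose a lift of each of them to $D^r$, and let $C$ be the set of all these lifts. Given $w$ of degree $d$, choose $\iota$ as in Proposition \ref{prop-cube}, and let $C_w$ consist of the lifts which correspond to this $\iota$. Now apply the proposition to $\theta(b)$.
\endproof

\subsection{Lebesgue density}

We use the density theorem in the form employed in \cite{GL}.

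\begin{thm}\cite[Proposition 2.10]{Miller}\label{thm-density}
Let $\mu$ be a Borel probability measure on a Polish space with a compatible ultrametric, and let $E$ be a Borel set. For almost every $a \in E$, the ratio $\mu(E \cap U)/\mu(U)$ tends to $1$ as the radius of the ball $U$ around $a$ tends to $0$.
\end{thm}

\begin{cor}\label{cor-density}
If $H \subset W$ is a closed subgroup, then every locally non-degenerate set $\Omega \subset H^r$ has full measure.
\end{cor}

\proof The cosets of the groups $\St_H(\ell)^r$ are the balls of a compatible ultrametric on $H^r$. The complement of $\Omega$ fills a proportion at most $1-\alpha$ of each small ball, so it has density $1$ at no point. By Theorem \ref{thm-density} it is a null set.
\endproof

\subsection{Proof of Theorem \ref{thm-words}}

Let $w$ have degree $n$, and let $\Omega$ be the open set $\{a \in G^r \mid w(a) \ne 1\}$. Let $U$ be a coset of $D^r$, where $D = \St_G(\ell)$.

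The pair $(G,D)$ carries a chain of length $n$. If $G$ is weakly branch, this follows from Proposition \ref{prop-chainbranch}, since $D$ contains $\rist_G(v)$ for all $v$ of level at least $\ell$. If $\sum_k\gamma_k(G) = \infty$, then $\sum_j\rho_j(G) = \infty$ by \eqref{eq-sums}. As $\rho_j(D) = \rho_j(G)$ for $j \geq \ell$, Proposition \ref{prop-chainrates} applies to $\pi_k(G)$ and $\pi_k(D)$ for large $k$.

Let $C_w \subset D^r$ be given by Corollary \ref{cor-cube}. For each $b \in U$ there is $h \in C_w$ with $bh \in \Omega \cap U$. Thus
$$U = \bigcup_{h \in C_w}(\Omega \cap U)h^{-1},$$
and the invariance of the Haar measure gives $\mu(U) \leq 2^n\mu(\Omega \cap U)$. So $\Omega$ is locally non-degenerate with $\alpha = 2^{-n}$, and it has full measure by Corollary \ref{cor-density}. \qed

\section{Free subgroups of stabilizers}\label{sec-stabilizers}

Theorem \ref{thm-words} excludes one relation at a time. To exclude all relations of degree at most $n$ together, we make a single tuple imitate, in different parts of the tree, all the tuples $bh$ of Corollary \ref{cor-cube}.

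\subsection{Proof of Theorem \ref{thm-branch}}

By Section \ref{subsec-coordinates} we may assume that $G \subset W$. It is essential in the next lemma that $N(n)$ does not depend on the group which carries the chain.

\begin{lemma}\label{lemma-rist}
Let $G \subset W$ be closed and weakly branch. For every vertex $u$ and every $n \geq 1$ there is a continuous homomorphism $F \to \rist_G(u)$ whose kernel contains no non-trivial word of degree at most $n$.
\end{lemma}

\proof Let $N = N(n)$, and choose distinct descendants $v_1,\ldots,v_N$ of $u$ which lie in one level. Their rigid stabilizers are conjugate in $G$ and have disjoint supports. So $\rist_G(u)$ has a closed subgroup isomorphic to $D^N$, where $D = \rist_G(v_1)$.

Identify the subtree rooted at $v_1$ with $T$, and let $Q \subset W$ be the group induced on it by the stabilizer of $v_1$. Then $Q$ is closed and level-transitive. The group $D$ acts faithfully on the subtree, as a closed normal subgroup of $Q$ with non-trivial rigid stabilizers. By Proposition \ref{prop-chainbranch}, the pair $(Q,D)$ carries a chain of length $n$.

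Let $C \subset D^r$ be given by Corollary \ref{cor-cube}, which we apply with $b = 1$. The homomorphism $F \to D^{|C|}$ defined by $w \mapsto (w(h))_{h \in C}$ is non-trivial on every word of degree at most $n$. Since $|C| \leq N$, the lemma follows.
\endproof

\proof \emph{(of Theorem \ref{thm-branch})} For $n \geq 1$ let $u_n$ be a child of $x|n$ other than $x|(n+1)$. The sets $\partial T_{u_n}$ are pairwise disjoint, they do not contain $x$, and they converge to $x$. Since $G$ is closed and $\rist_G(u_n) \subset \St_G(n+1)$, the full product $\prod_{n \geq 1}\rist_G(u_n)$ is a closed subgroup of $G_x$.

Let $f_n: F \to \rist_G(u_n)$ be given by Lemma \ref{lemma-rist}, and let $f = (f_n)_{n \geq 1}: F \to G_x$. If $w \ne 1$ has degree $d$, then $f(w)$ acts non-trivially on $\partial T_{u_n}$ for every $n \geq d$. Hence $f(w) \notin [G]_x$. In particular, the continuous homomorphism $f$ is injective. As $F$ is compact, $f$ is an isomorphism onto a closed subgroup.
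\endproof

\subsection{Proof of Theorem \ref{thm-random}}

Rigid stabilizers are no longer available, and the density theorem takes their place. Let $G$ and $x$ be as in the theorem, and set $J = G_x$ and $J_m = J \cap \St_G(m)$.

Fix $k \geq 1$. The group $J$ fixes the vertex $x|\ell$, so it acts on the first $k$ levels of the subtree rooted there. Let $\psi_\ell: J \to W_k$ be this action. Its kernel contains $J_{\ell+k}$.

\begin{lemma}\label{lemma-window}
Let $0 < \gamma < \dim G$. For all sufficiently large $\ell$ we have
$$\sum_{i<k}\rho_i(\psi_\ell(J_\ell)) \geq k\gamma/2 - 3.$$
\end{lemma}

\proof Take $\ell$ so large that all levels $j \geq \ell$ are active for $G$, and $\gamma_j(G) \geq \gamma$ for all $j \geq \ell$. By Lemma \ref{lemma-constants}, each layer $L_j(G)$ with $j \geq \ell$ contains the constants. Adjusting one coordinate at a time and using that $G$ is closed, we see that $\St_G(j)$ is transitive on $\partial T_{x|j}$ for all $j \geq \ell$.

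Let $j = \ell+i$ with $i<k$. As $G$ is transitive on $V_\ell$, the restrictions of $L_j(G)$ to the $p^\ell$ subtrees rooted in $V_\ell$ all have the same dimension. So the restriction to the subtree at $x|\ell$ has dimension at least $p^i\rho_j(G)$. Within it, the functions which vanish at $x|j$ form a subspace of codimension at most $1$.

Each function in this subspace is the restriction of $g_j$ for some $g \in \St_G(j)$ which fixes $x|(j+1)$. Multiplying $g$ by an element of $\St_G(j+1)$, we can arrange that $g$ fixes $x$, without changing $g_j$. So the function belongs to $L_i(\psi_\ell(J_\ell))$. This shows that
$$\rho_i(\psi_\ell(J_\ell)) \geq \rho_{\ell+i}(G) - p^{-i}.$$
By \eqref{eq-sums} we have $\sum_{i<k}\rho_{\ell+i}(G) \geq k\gamma/2 - 1$. Since $\sum_{i \geq 0} p^{-i} \leq 2$, the lemma follows.
\endproof

For $n,q \geq 1$, let $\Omega_{n,q}$ be the set of $a \in J^r$ such that $w(a)$ acts non-trivially on $\partial T_{x|q}$ for every non-trivial word $w$ of degree at most $n$. Its complement is the projection of a compact subset of $F \times J^r$, so $\Omega_{n,q}$ is open.

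\begin{prop}\label{prop-omega}
The set $\Omega_{n,q} \subset J^r$ is locally non-degenerate.
\end{prop}

\proof Fix $0<\gamma<\dim G$, and choose $k$ with $k\gamma/2 - 3 > 2(n-1)$. The group $W_k$ has finitely many subgroups. By a diagonal argument there are an infinite set $I$ of levels and subgroups $D_m \subset W_k$, $m \geq 0$, such that for each $m$
$$\psi_\ell(J_m) = D_m \quad \textrm{ for all sufficiently large } \ell \in I.$$
The sequence $D_m$ is decreasing, so there are $m_0$ and $D$ such that $D_m = D$ for all $m \geq m_0$. The group $D$ is normal in $Q = D_0$. For large $\ell \in I$ we have $D = \psi_\ell(J_{m_0}) \supset \psi_\ell(J_\ell)$. By Lemma \ref{lemma-window} and Proposition \ref{prop-chainrates}, the pair $(Q,D)$ carries a chain of length $n$. So by Corollary \ref{cor-cube},
\begin{align}\label{eq-coset}
\textrm{no word of degree at most } n \textrm{ is trivial on a whole coset } bD^r \subset Q^r.
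\end{align}

Put $s = |D|^r$. We show that $\Omega_{n,q}$ fills a proportion at least $s^{-s}$ of every ball $U = aJ_m^r$ with $m \geq m_0$.

There is $b \in Q^r$ such that $\psi_\ell(a) = b$ for infinitely many $\ell \in I$. Among these levels choose successively $\ell_1 < \cdots < \ell_s$, with $\ell_1 \geq \max\{m,q\}$, so large that
$$\psi_{\ell_i}(J_m) = D \ \textrm{ for } 1 \leq i \leq s, \qquad \psi_{\ell_{i+1}}(J_{\ell_i+k}) = D \ \textrm{ for } 1 \leq i < s.$$
Consider the homomorphism $\Psi = (\psi_{\ell_1},\ldots,\psi_{\ell_s}): J_m \to D^s$. Its first coordinate is surjective. On the subgroup $J_{\ell_i+k} \subset J_m$ the first $i$ coordinates are trivial, and the next coordinate is surjective. Hence $\Psi$ is surjective.

It follows that if $a'$ is distributed uniformly in $U$, then $\psi_{\ell_1}(a'),\ldots,\psi_{\ell_s}(a')$ are independent and uniform in the coset $bD^r$. This coset has $s$ elements, so with probability at least $s^{-s}$ all of them occur. Suppose they do, and let $w$ have degree at most $n$. By \eqref{eq-coset} there is $i$ such that
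$$\psi_{\ell_i}(w(a')) = w(\psi_{\ell_i}(a')) \ne 1.$$
Then $w(a')$ moves a point of $\partial T_{x|\ell_i} \subset \partial T_{x|q}$. So $a' \in \Omega_{n,q}$.
\endproof

\proof \emph{(of Theorem \ref{thm-random})} By Proposition \ref{prop-omega} and Corollary \ref{cor-density}, the set $\bigcap_{n,q}\Omega_{n,q}$ has full measure in $J^r$. For $a$ in this set we have $w(a) \notin [G]_x$ for every non-trivial $w \in F$. Hence $w \mapsto w(a)$ is an isomorphism of $F$ onto a closed subgroup of $G_x$ which meets $[G]_x$ trivially.
\endproof

\section{A free action of positive dimension}\label{sec-example}

The following example shows that a sparse set of inactive levels is enough to make all stabilizers trivial.

\begin{thm}\label{thm-example}
There is a closed subgroup $G \subset W$ with $\dim G = 1/p$ which acts freely and transitively on $\partial T$. In particular, no vertex stabilizer in $G$ induces a weakly branch group on its subtree.
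\end{thm}

\proof Let $\Sigma = \{2,4,8,\ldots\}$. We construct transitive groups $Q_k \subset W_k$ such that $Q_{k+1}$ projects onto $Q_k$, starting with $Q_0 = \{1\}$. Let $P_k$ be the stabilizer of the zero vertex in $Q_k$, and write $\pi_m$ also for the projection $Q_k \to Q_m$.

If $k \notin \Sigma$, let $Q_{k+1}$ be the full preimage of $Q_k$ in $W_{k+1}$. If $k \in \Sigma$, then $k-1 \notin \Sigma$, so $L_{k-1}(Q_k) = A_{k-1}$ and $P_k$ is non-trivial. Let $m$ be the least index with $\pi_m(P_k) \ne \{1\}$, and let $P' \subset P_k$ be the preimage of a subgroup of index $p$ in $\pi_m(P_k)$. By Lemma \ref{lemma-step}, the action of $Q_k$ on $Q_k/P'$ defines a transitive group $Q_{k+1} \subset W_{k+1}$. It projects isomorphically onto $Q_k$, and $P_{k+1}$ projects onto $P'$.

Let $G \subset W$ be the inverse limit of the groups $Q_k$. It is closed and level-transitive, so it is transitive on $\partial T$. For fixed $m$ the groups $\pi_m(P_k)$, $k \geq m$, decrease. We claim that they are eventually trivial. This is clear for $m=0$. If it holds for $m-1$, then each sufficiently large $k \in \Sigma$ with $\pi_m(P_k) \ne \{1\}$ makes this finite group strictly smaller, which proves the claim for $m$. So the stabilizer of the zero path is trivial, and the action is free.

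We have $\rho_k(G) = 0$ for $k \in \Sigma$, and $\rho_k(G) = 1$ otherwise. If $k \notin \Sigma$, then $\gamma_{k+1}(G) \geq (p-1)/p \geq 1/p$. As $k \to \infty$ in $\Sigma$, we have $\gamma_k(G) \to 1$ because the gaps in $\Sigma$ grow, and so $\gamma_{k+1}(G) \to 1/p$. Thus $\dim G = 1/p$.

Finally, the stabilizer of a vertex $v$ acts freely on $\partial T_v$. So in the induced group the rigid stabilizers of all proper descendants of $v$ are trivial.
\endproof

\section{Applications}\label{sec-applications}

It remains to deduce the two statements about Conjecture \ref{conj-av} from the Introduction.

\subsection{Proof of Corollary \ref{cor-av}}

In each case we check the hypotheses of Theorem \ref{thm-random}, and then take $r=2$.

Suppose $G$ is self-similar, that is, the section of every element of $G$ at every vertex belongs to $G$. If $g \in \St_G(j+1)$ and $g_{j+1} \ne 0$, then some section of $g$ at the first level lies in $\St_G(j)$ and has a non-zero label at level $j$. So if $j+1$ is active, then $j$ is active. Since $G$ is infinite, all levels are active. If $G$ is transitive on $V_j$, then $L_j(G)$ contains the constants by Lemma \ref{lemma-constants}, and $G$ is transitive on $V_{j+1}$. So $G$ is level-transitive, which settles (1).

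If a level $k \geq 1$ is not active, then $|\pi_{k+1}(G)| = |\pi_k(G)|$, and so $\gamma_{k+1}(G) \leq \gamma_k(G)/p$. If this happens infinitely often, then
$$0 < \liminf_{k \to \infty} \gamma_k(G) \leq \frac{1}{p}\limsup_{k \to \infty}\gamma_k(G) \leq \frac{1}{p}.$$
This is impossible in cases (2) and (3). \qed

\subsection{Proof of Theorem \ref{thm-laws}}

We first recall why a non-trivial abstract word is non-trivial in $F$, with degree at most its length. Write it in reduced form as $y_{i_1}^{e_1}\cdots y_{i_d}^{e_d}$, where consecutive indices are distinct. Let $q_s$ be the largest power of $p$ which divides $e_s$. The coefficient of $X_{i_1}^{q_1}\cdots X_{i_d}^{q_d}$ in the Magnus expansion is $\prod_s (e_s/q_s)$, which is non-zero in $\mF_p$, and $\sum_s q_s \leq \sum_s |e_s|$.

So in (1) we may assume that a pro-$p$ word $w$ of degree $n$ is trivial on $G^r$. Then it is trivial on $Q^r$, where $Q = \pi_k(G)$. By Corollary \ref{cor-cube}, the pair $(Q,Q)$ carries no chain of length $n$. Proposition \ref{prop-chainrates} gives $\sum_{j<k}\rho_j(G) \leq 2(n-1)$ for every $k$, and \eqref{eq-sums} gives $\sum_k\gamma_k(G) \leq 4(n-1)$.

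In (2) we have $\sum_k\gamma_k(G) = \infty$. By Theorem \ref{thm-words}, each of the countably many non-trivial abstract words is non-trivial at almost every point of $G^r$. So almost every tuple freely generates an abstract free group. If $G$ is topologically generated by $r$ elements, then its Frattini subgroup is open, and the generating $r$-tuples form a non-empty open set. This set has positive measure, so it contains a tuple which freely generates a free group. \qed

\end{document}
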